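\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\bd}{\underline{d}}
\newcommand{\pnk}{\mathbb{P}^{n_1}\times\cdots\times\mathbb{P}^{n_k}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\begin{document}

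\title{Maximal rank: stable sheaves, syzygies and fat points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hilbert function and the syzygies of a scheme of fat points are governed by
the conditions it imposes on sections of vector bundles. We prove that on a
projective variety of dimension at least two, general fat points impose
conditions of maximal rank on all high twists of a slope stable sheaf, with a
bound that is polynomial in the multiplicities. This determines the minimal free
resolution of sufficiently many general fat points in $\pr^n$. It also proves the
asymptotic form of Musta\c{t}\u{a}'s minimal resolution conjecture, for fat as
well as reduced points, on every sufficiently positively embedded smooth variety
of dimension at least two.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, the ground field $\kk$ is algebraically closed of characteristic
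zero. A scheme of fat points $Z=m_1P_1+\cdots+m_sP_s$ with general support can
have an unexpected Hilbert function, and it can have unexpected syzygies even
when its Hilbert function is the expected one. We show that in $\pr^n$, and on
many other varieties, both phenomena disappear once the number of points is large
compared with the multiplicities.

Our starting point is the work of Sidman and Van Tuyl \cite{SVT}, who related the
regularity, the syzygies and the Hilbert function of fat points in $\pnk$ and
obtained bounds for them. For exact values in arbitrary dimension there are two
basic asymptotic theorems. Alexander and Hirschowitz \cite{AH} proved that general
fat points of bounded multiplicity impose conditions of maximal rank on all high
twists of a line bundle, on any projective variety. Hirschowitz and Simpson
\cite{HS} proved that sufficiently many general \emph{reduced} points of $\pr^n$
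have the Betti numbers predicted by the minimal resolution conjecture of Lorenzini
\cite{Lo}. (The conjecture can fail for small sets of points \cite{EPSW}.) Their
theorem amounts to maximal rank for the twists of the bundles $\Omega^p_{\pr^n}$.

Syzygies of many general fat points have been studied mainly in the plane. There,
Harbourne \cite{H} has conjectured the answer for equal multiplicities; see
\cite{HHF} for results on square numbers of points and \cite{BI} for
multiplicities at most three. The recent theorems of OpenAI on Nagata's conjecture
and multipoint Seshadri constants (see \cite{It}) concern line bundles in the
opposite regime, where the multiplicity tends to infinity.

In another direction, Musta\c{t}\u{a} \cite{Mu} extended the minimal resolution
conjecture to general reduced points on an arbitrary variety $X\subseteq\pr^N$.
Farkas, Musta\c{t}\u{a} and Popa \cite{FMP} proved it for canonical curves, and
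showed that it fails for curves of genus at least four and large degree. In higher
dimension it has been established in special cases, such as certain surfaces of
low degree (cf.\ \cite{BMMN,Ca}).

All of these are questions about the rank of a restriction map
\[
H^0(X,F(d))\longrightarrow H^0(Z,F(d)|_Z).
\]
Our main result, Theorem \ref{thm: main}, says that if $n=\dim X\ge2$ and $F$ is
slope stable, then this map has maximal rank for every general $Z$ with
multiplicities at most $m$ and every $d\ge Cm^{4n^2}$. Here $C$ depends only on the
polarized variety and on $F$. The conclusion is false for slope unstable sheaves,
and it is false on curves. In characteristic zero the theorem contains those of
\cite{AH} (for $n\geq 2$) and \cite{HS}, neither of which is used in the proof. As
far as we know, it is new even for reduced points.

The paper is organized as follows. In \S1 we introduce a stability condition on a
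space of sections, in terms of the jets of its subspaces, and verify it in the
cases we need. In \S2 we show that for a stable space, maximal rank can fail only
when the number of conditions is within a bounded distance of the dimension. The
exchange argument used there goes back to \AA dlandsvik \cite{Ad} and Nenashev
\cite{Ne}, and was developed by Taveira Blomenhofer and Casarotti \cite{TC} for
irreducible representations. In our version stability takes the place of the group
action.

The remaining error is removed in \S3 and \S4. We let a bounded number of the
points collide so that the limit imposes fixed conditions, together with a few
conditions that depend linearly on a great many parameters. The construction uses
the simple residues of the differential Horace method \cite{AH} and, as in
\cite{Ev}, points that move at different speeds; see \cite{GO} for another use of
collisions. If the rank were not maximal, differentiating in the parameters would
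produce a section satisfying far more conditions than \S2 allows. This last step
is in the spirit of Terracini's lemma and of Faltings' cohomological criterion for
semistability on a curve \cite{Fa}. The same argument gives the multigraded Hilbert
function and regularity of general fat points in $\pnk$ in all multidegrees with
large coordinates (Corollary \ref{cor: products}).

In \S5 we turn to syzygies. Theorem \ref{thm: syzygies} gives the Betti numbers of
general fat points of large degree on any smooth variety of dimension at least
three whose syzygy bundle is stable, and on surfaces under one further hypothesis.
It applies to $\pr^n$, to smooth complete intersections of dimension at least
three, to Grassmannians, and to all sufficiently positive embeddings of smooth
varieties of dimension at least two (Corollary \ref{cor: examples}). For general
$Z\subseteq\pr^n$ with $\deg Z\ge C_nm^{4n^3}$, the $p$th module in the minimal
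free resolution of $I_Z$ is
\begin{equation}\label{eq: resolution}
S(-a-p)^{\max\{\chi_p,0\}}\oplus S(-a-p-1)^{\max\{-\chi_{p+1},0\}},
\end{equation}
where $S=\kk[x_0,\ldots,x_n]$, $a$ is the least positive integer with
$\binom{n+a}{n}>\deg Z$, and
\[
\chi_p=\binom{a+p-1}{p}\binom{a+n}{n-p}-\binom np\deg Z.
\]

We have not tried to optimize the exponents, and our results say nothing about a
fixed number of points of very large multiplicity. An appendix contains a uniform
version of a standard estimate for sections of subsheaves.

\section{Setup}

\subsection{Fat points and jets}
Let $X$ be an integral variety of dimension $n\ge2$, and let $F$ be a torsion-free
coherent sheaf of rank $r\ge1$ on $X$. All points are taken in the open set
$X^\circ$ where $X$ is smooth and $F$ is locally free. For $\mu\ge1$ set
\[
b(\mu)=\binom{n+\mu-1}{n}\le\mu^n,\qquad J^\mu_P=F_P/\mathfrak m_P^\mu F_P,
\]
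so that $\dim J^\mu_P=rb(\mu)$. The fat point scheme $Z=m_1P_1+\cdots+m_sP_s$ has
degree $\sum b(m_i)$.

If $W\subseteq H^0(X,F)$ is a finite dimensional subspace, we write $W(-Z)$ for the
kernel of
\[
W\longrightarrow J^{m_1}_{P_1}\oplus\cdots\oplus J^{m_s}_{P_s}.
\]
We say that $Z$ is \emph{independent} on $W$ if this map is surjective, and that
$Z$ has \emph{maximal rank} on $W$ if it is injective or surjective. The rank is
lower semicontinuous on $(X^\circ)^s$. A statement about \emph{general} $Z$ is
asserted, for given multiplicities, on a dense open subset of $(X^\circ)^s$.

\subsection{Stable spaces of sections}
Let $\rho_\mu(W)$ denote the rank of $W\to J^\mu_P$ at a general point $P$.

\begin{definition}\label{def: m-stable}
The space $W$ is \emph{$m$-stable} if
\[
\frac{\dim W'}{\dim W}<\frac{\rho_\mu(W')}{rb(\mu)}
\]
for every nonzero subspace $W'\subseteq W$ and every $\mu\le m$ such that
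$\rho_\mu(W')<rb(\mu)$.
\end{definition}

We check this condition with generalized Wronskians. Let $K=\kk(X)$, choose a
transcendence basis $z_1,\ldots,z_n$ with derivations
$\partial_1,\ldots,\partial_n$, and identify the generic fiber of $F$ with $K^r$.
Order the pairs $(\alpha,j)\in\N^n\times\{1,\ldots,r\}$ first by $|\alpha|$, then
lexicographically by $\alpha$, and then by $j$. Each pair defines an element
$f\mapsto\partial^\alpha f_j$ of the $K$-vector space
$\operatorname{Hom}_\kk(W,K)$. Let $A_j(W)$ be the set of $\alpha$ for which this
element is not a $K$-linear combination of earlier ones. When $r=1$ we write
$A(W)$. Put $\Delta_\mu=\{\alpha\in\N^n : |\alpha|<\mu\}$.

\begin{lemma}\label{lem: wronskian}
With this notation,
\begin{enumerate}
\item[$(i)$] if $\alpha\notin A_j(W)$, then $A_j(W)$ is disjoint from
$\alpha+\N^n$.
\item[$(ii)$] $\sum_j|A_j(W)\cap\Delta_\mu|=\rho_\mu(W)$ and
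$\sum_j|A_j(W)|=\dim W$.
\item[$(iii)$] if $W\subseteq L^{\oplus r}$ for a finite dimensional
$L\subseteq K$, then $A_j(W)\subseteq A(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, differentiate a relation expressing $\partial^\alpha f_j$ in terms of
earlier elements. The first equality in $(ii)$ holds because the $z_i$ are local
coordinates at a general point. The second follows since $W\to J^\mu_P$ is
injective for $\mu\gg0$. For $(iii)$, apply a relation valid on $L$ to the $j$th
component.
\end{proof}

Let $R$ be the $\N^k$-graded coordinate ring of $\pnk$, where
$n=n_1+\cdots+n_k$.

\begin{lemma}\label{lem: polynomials}
Suppose that $\bd\in\N^k$ satisfies $d_j+1\ge2nm\,b(m)$ for all $j$. Then every
subspace $W\subseteq R_{\bd}$ with $\dim W\ge\frac12\dim R_{\bd}$ is $m$-stable.
\end{lemma}

\begin{proof}
In affine coordinates $R_{\bd}$ is spanned by monomials, and $\partial^\alpha$
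annihilates $R_{\bd}$ unless $z^\alpha$ is one of them. Let $0\ne W'\subseteq W$
satisfy $\rho_\mu(W')<b(\mu)$ for some $\mu\le m$. By Lemma \ref{lem: wronskian},
$A(W')$ misses $\alpha+\N^n$ for some $\alpha$ with $|\alpha|<m$. If
$\underline a$ is the multidegree of $z^\alpha$, then
\[
\frac{\dim W'}{\dim R_{\bd}}\le1-\frac{\dim R_{\bd-\underline a}}{\dim R_{\bd}}
=1-\prod_{j=1}^k\prod_{i=1}^{n_j}\Bigl(1-\frac{a_j}{d_j+i}\Bigr)
\le\sum_{j=1}^k\frac{n_ja_j}{d_j+1}<\frac1{2b(m)}.
\]
Hence $\dim W'/\dim W<1/b(m)\le\rho_\mu(W')/b(\mu)$.
\end{proof}

\subsection{Stable sheaves}
Now let $X$ be projective with an ample line bundle $\OO(1)$. For a nonzero
torsion-free sheaf $G$, put $p_G(d)=\chi(G(d))/\rk G$.

\begin{definition}\label{def: stable}
The sheaf $F$ is \emph{stable modulo constants} if $p_F(d)-p_{F'}(d)\to+\infty$ as
$d\to\infty$ for every subsheaf $F'\subseteq F$ with $0<\rk F'<r$.
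\end{definition}

Slope stability asks that the coefficient of $d^{n-1}$ in $p_F-p_{F'}$ be positive.
Since $n\ge2$, every slope stable sheaf is stable modulo constants. In particular,
so is every line bundle.

\begin{example}\label{ex: unstable}
Suppose instead that $p_F-p_{F'}\to-\infty$ for some $F'$, as happens when $F$ is
slope unstable. For $d\gg0$ there are schemes $Z$ of general points with
$p_F(d)\le\deg Z<p_{F'}(d)$. A nonzero section of $F'(d)$ then vanishes on $Z$,
although $h^0(F(d))\le r\deg Z$. So maximal rank fails in every large degree.
\end{example}

\begin{proposition}\label{prop: sheaves}
Let $\OO(1)$ be very ample and let $F$ be stable modulo constants. There are
constants $C,\kappa>0$ such that, for all $m\ge1$ and $d\ge Cm^{n+1}$, every
subspace of $H^0(X,F(d))$ of codimension less than $\kappa d$ is $m$-stable.
\end{proposition}

\begin{proof}
Put $h=p_F(d)$. For $d\gg0$ we have $h^0(F(d))=rh$, and Lemma \ref{appendix lemma}
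provides $\kappa>0$ with
\begin{equation}\label{eq: subsheaf}
h^0(F'(d))\le(\rk F')\,h-\kappa d
\quad\text{for all $F'\subseteq F$ with $0<\rk F'<r$.}
\end{equation}
Let $0\ne W'\subseteq H^0(F(d))$ and $\mu\le m$ satisfy
$\rho:=\rho_\mu(W')<rb(\mu)$. It is enough to prove that
\begin{equation}\label{eq: margin}
\dim W'\le\frac{\rho h}{b(\mu)}-\kappa d,
\end{equation}
because the right side is less than $\rho\dim W/(rb(\mu))$ whenever
$\dim W>rh-\kappa d$.

Fix an embedding $F\subseteq\OO(c)^{\oplus r}$ and let $L=H^0(\OO(d+c))$, viewed
inside $K$. Then $\dim L=h+O(d^{n-1})$, where implied constants depend only on
$X$, $\OO(1)$ and $F$. By B\'ezout's theorem a nonzero element of $L$ vanishes to
order at most $(d+c)\deg X$ at a smooth point, so $|\alpha|\le(d+c)\deg X$ for all
$\alpha\in A(L)$. Write $A_j=A_j(W')\subseteq A(L)$, and let $r'<r$ be the number
of indices with $A_j\supseteq\Delta_\mu$.

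If the other $A_j$ are all empty, then $\rho=r'b(\mu)$, and $W'$ generates a
subsheaf of $F(d)$ of rank $\rho_1(W')=r'>0$. In this case (\ref{eq: margin})
follows from (\ref{eq: subsheaf}).

Otherwise $\rho\ge r'b(\mu)+1$. If $A_j\not\supseteq\Delta_\mu$, then by Lemma
\ref{lem: wronskian} $(i)$ each of its elements has a coordinate less than $m$, so
$|A_j|=O(md^{n-1})$. Therefore
\[
\dim W'\le r'h+O(md^{n-1})\le\frac{\rho h}{b(\mu)}-\frac h{m^n}+O(md^{n-1}).
\]
Since $h$ grows like $d^n$, this gives (\ref{eq: margin}) for $d\ge Cm^{n+1}$ with
$C$ large.
\end{proof}

\section{Maximal rank up to a bounded error}

In this section and the next two, all multiplicities $m_i$ are at most $m$, and
\[
B=rb(m).
\]

\begin{proposition}\label{prop: exchange}
Let $W$ be $m$-stable and let $Z$ be a general fat point scheme. By deleting at
most $B$ of the points of $Z$ one obtains a scheme of maximal rank on $W$.
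\end{proposition}

\begin{proof}
The number $\rho_m(W(-Z))$, computed for general $Z$, lies between $0$ and $B$ and
does not decrease when a point is deleted. Delete points for as long as some
deletion increases it. After at most $B$ steps we reach a general scheme, again
denoted $Z=m_1P_1+\cdots+m_sP_s$, such that
\begin{equation}\label{eq: stationary}
\rho_m(W(-Z_i))=\rho_m(W(-Z))\quad\text{for all $i$, where } Z_i=Z-m_iP_i.
\end{equation}
We show that this $Z$ has maximal rank. We may assume $s\ge1$.

For a further general point $Q$, let $T\subseteq J^m_Q$ be the image of $W(-Z)$.
It is a rational function of $(P_1,\ldots,P_s,Q)$ with values in a Grassmann bundle
over $X^\circ$. By (\ref{eq: stationary}), $T$ is also the image of $W(-Z_i)$, so
it does not depend on $P_i$. As this holds for every $i$, the space $T=T(Q)$
depends only on $Q$. Set
\[
W'=\{f\in W : \text{the image of $f$ in $J^m_Q$ lies in $T(Q)$ for general $Q$}\}.
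\]
This space does not depend on $Z$. For general $Z$ it contains every $W(-Z_i)$.
Taking $Q=P_i$, we see that $W(-Z_i)$ and $W'$ both have image $T(P_i)$ in
$J^m_{P_i}$. Hence they have the same image $T_i$ in $J^{m_i}_{P_i}$, and
$\dim T_i=\rho_{m_i}(W')$.

It follows that $W'$ maps onto $\bigoplus T_i$. If $f\in W$ maps into
$\bigoplus T_i$, then $f$ differs from an element of $W'$ by an element of
$W(-Z)\subseteq W'$, so $f\in W'$. Thus
\begin{equation}\label{eq: two}
\dim W'\ge\sum_i\rho_{m_i}(W'),\qquad
\dim W/W'\le\sum_i\bigl(rb(m_i)-\rho_{m_i}(W')\bigr).
\end{equation}

If $T=0$ then $W(-Z)=0$, and if $T=J^m_Q$ then $Z$ is independent on $W$. Suppose
that neither holds, and let $\theta=\dim W'/\dim W$. Stability with $\mu=m$ gives
$0<\theta<1$. Consequently $\rho_{m_i}(W')>\theta rb(m_i)$ for every $i$, either by
stability or because $\rho_{m_i}(W')=rb(m_i)$. The first inequality in
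(\ref{eq: two}) now gives $\dim W>r\deg Z$ and the second gives $\dim W<r\deg Z$,
a contradiction.
\end{proof}

\begin{corollary}\label{cor: error}
Let $W$ be $m$-stable and let $Z$ be a general fat point scheme.
\begin{enumerate}
\item[$(i)$] If $r\deg Z\ge\dim W+B^2$, then $W(-Z)=0$.
\item[$(ii)$] If $r\deg Z\le\dim W-B^2$, then $Z$ is independent on $W$.
\end{enumerate}
\end{corollary}

\begin{proof}
Deleting at most $B$ points lowers $r\deg Z$ by at most $B^2$, so $(i)$ follows
from Proposition \ref{prop: exchange}. For $(ii)$, add $B$ general points of
multiplicity $m$ to $Z$ before applying the proposition. We obtain an independent
scheme in which at least as many new points survive as old points were deleted.
After relabeling, it contains a scheme with the multiplicities of $Z$.
\end{proof}

\section{Collisions of fat points}

We now construct a limit of fat point schemes that depends on many parameters. Set
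\begin{equation}\label{eq: constants}
t=12nrB^3,\qquad D=tm.
\end{equation}
Fix distinct vectors $q_i=(1,x_i)\in\kk^n$, for $i=1,\ldots,t$. This is possible
because $n\ge2$. Let $m_1,\ldots,m_s\le m$ be multiplicities with
\begin{equation}\label{eq: e}
\sum_{i=1}^sb(m_i)=b(D)+e,\qquad B^2\le e\le3B^2.
\end{equation}

Let $G$ be the space of polynomials of degree less than $D$ in $z_1,\ldots,z_n$. It
has dimension $b(D)$. Write $g_j$ for the homogeneous part of degree $j$ of
$g\in G$. We also view $G$ as the space of forms of degree $D-1$ on $\pr^n$, and
$q_i$ as a point of the hyperplane at infinity. Any $t$ distinct points of
multiplicity at most $m$ are independent on $G$, as one sees by taking products of
linear forms. In particular $tb(m)\le b(D)$, so $s>t$.

For $i\le t$, the conditions for $g$ to vanish to order $m_i$ at $q_i$ are
\begin{equation}\label{eq: infinity}
\bigl(\partial_x^\alpha g_{D-l}\bigr)(1,x_i)=0,\qquad l\ge1,\quad|\alpha|+l\le m_i,
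\end{equation}
where $x$ stands for the last $n-1$ variables. Exactly one of them has $l=m_i$,
namely the vanishing of
\[
\lambda_i(g)=g_{D-m_i}(q_i).
\]
The others define the simple residue of \cite{AH}. Let $G'\subseteq G$ be cut out
by the conditions (\ref{eq: infinity}) with $l<m_i$, for $i=1,\ldots,t$. Choose
general points $a_{t+1},\ldots,a_s\in\kk^n$, let $Z^*=\sum_{i>t}m_ia_i$, and set
\[
U=G'(-Z^*),\qquad
E=\Bigl\{\nu\in\kk^t : \sum_i\nu_i\lambda_i=0\text{ on }U\Bigr\}.
\]

\begin{lemma}\label{lem: code}
The map $(\lambda_1,\ldots,\lambda_t):U\to\kk^t$ is injective, $\dim E=e$, and
every nonzero vector of $E$ has more than $t-4B^2$ nonzero coordinates.
\end{lemma}

\begin{proof}
For $I\subseteq\{1,\ldots,t\}$, let $G_I\subseteq G'$ be the common kernel of the
$\lambda_i$ with $i\in I$. Since the conditions (\ref{eq: infinity}) are
independent, (\ref{eq: e}) gives
\[
\dim G_I=\deg Z^*+t-e-|I|.
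\]
The codimension of $G_I$ in $G$ is at most $tb(m)\le t^2/4\le b(D)/2$, and
$D\ge2nm\,b(m)$. So $G_I$ is $m$-stable by Lemma \ref{lem: polynomials}. We apply
Corollary \ref{cor: error} in rank one, where the error term is $b(m)^2\le B^2$.

For $|I|=t$ we get $G_I(-Z^*)=0$, which is the injectivity. For $|I|\le t-4B^2$ we
get $\dim G_I(-Z^*)=t-e-|I|$. Thus $\dim U=t-e$, so $\dim E=e$, and any $t-4B^2$ of
the $\lambda_i$ are linearly independent on $U$.
\end{proof}

Let $V\subseteq H^0(X,F)$ be finite dimensional, and suppose that $V\to J^{D+1}_P$
is surjective at some point $P$. Choose local coordinates $z_1,\ldots,z_n$ centered
at $P$ and a trivialization of $F$ near $P$. Let $V_D=V(-DP)$. For $f\in V_D$, the
Taylor term $f_D$ is a form of degree $D$ with values in $\kk^r$. Since $D\ge t$,
\begin{equation}\label{eq: onto}
V_D\longrightarrow(\kk^r)^t,\quad f\longmapsto(f_D(q_1),\ldots,f_D(q_t)),
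\quad\text{is surjective.}
\end{equation}
For $\eta\in(\kk^*)^t$ define
\[
V_\eta=\Bigl\{f\in V_D : \sum_i\nu_i\eta_if_D(q_i)=0\text{ for all }\nu\in E\Bigr\}.
\]

\begin{proposition}\label{prop: collision}
Let $Y$ be a fat point scheme not containing $P$, and let $\eta\in(\kk^*)^t$. For
a general fat point scheme $Z_0$ with multiplicities $m_1,\ldots,m_s$,
\[
\dim V(-Z_0-Y)\le\dim V_\eta(-Y).
\]
\end{proposition}

\begin{proof}
By semicontinuity it suffices to prove the inequality for one choice of points with
coordinates in the field of Puiseux series in a variable $\tau$. Choose
$c_i\in\kk^*$ with $(-c_i)^{m_i}=\eta_i$, and place the $i$th point at
\[
z=\tau^{2-1/m_i}c_iq_i\quad(i\le t),\qquad z=\tau^2a_i\quad(i>t).
\]
These points tend to $P$, so jets at them can be computed from Taylor series at
$P$.

Choose a linear map $\sigma:G\otimes\kk^r\to V$ such that $\sigma(g)$ agrees with
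$g$ modulo $\mathfrak m_P^{D+1}$. After extension of scalars, every element of $V$
is uniquely of the form
\[
\tilde f=f+\sum_{j<D}\tau^{2(D-j)-1}\sigma(g_j),\qquad f\in V_D,\quad
g\in G\otimes\kk^r.
\]
We derive linear equations in $(f,g)$ from the vanishing of $\tilde f$ on $Z_0+Y$,
scale them so that no negative powers of $\tau$ occur, and set $\tau=0$. This can
only increase the dimension of the space of solutions. There are three kinds of
equations.

\smallskip\noindent
{\it The scheme $Y$.} All exponents $2(D-j)-1$ are positive, so the limit equations
say that $f$ vanishes on $Y$.

\smallskip\noindent
{\it The points with $i>t$.} We have
$\tilde f(\tau^2z)=\tau^{2D-1}(g(z)+O(\tau))$. The limit equations say that $g$
vanishes on $Z^*$.

\smallskip\noindent
{\it The points with $i\le t$.} Put $\mu=m_i$ and $w=2-1/\mu$, and use the
coordinates $(y,x)$ given by $z=\tau^wy\,(1,x)$. The point is $(c_i,x_i)$, and
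\begin{equation}\label{eq: expansion}
\tau^{-wD}\tilde f=\sum_{j=1}^{D}\tau^{j/\mu-1}y^{D-j}g_{D-j}(1,x)
+y^Df_D(1,x)+O(\tau^w).
\end{equation}
For $l\ge1$ let $\pi_l(u)=\prod_{j=1}^{l-1}(u-D+j)$. If $|\alpha|+l\le\mu$, the
operator $\partial_x^\alpha\pi_l(y\partial_y)$ has order less than $\mu$, so
applying it to (\ref{eq: expansion}) gives zero at $(c_i,x_i)$. This operator kills
the terms of the sum with $j<l$, while $\pi_l(D-l)\ne0$.

If $l<\mu$, the term with $j=l$ has a smaller exponent of $\tau$ than all other
surviving terms, and the limit equation is (\ref{eq: infinity}). If $l=\mu$, then
$\alpha=0$. The smallest surviving exponent is zero, and it occurs both for $j=\mu$
and in the term $y^Df_D$. Since $\pi_\mu(D)=(\mu-1)!$ and
$\pi_\mu(D-\mu)=(-1)^{\mu-1}(\mu-1)!$, the limit equation is
\[
g_{D-\mu}(q_i)=(-c_i)^\mu f_D(q_i)=\eta_if_D(q_i).
\]

\smallskip
Altogether, the limit system reads
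\[
f\in V_D(-Y),\qquad g\in U\otimes\kk^r,\qquad
\lambda_i(g)=\eta_if_D(q_i)\quad(i=1,\ldots,t).
\]
By Lemma \ref{lem: code}, the $\lambda_i$ identify $U$ with the annihilator of $E$
in $\kk^t$. So $g$ is determined by $f$, and it exists exactly when $f\in V_\eta$.
The space of solutions is therefore isomorphic to $V_\eta(-Y)$.
\end{proof}

\section{Maximal rank for stable sheaves}

We first prove a criterion for an arbitrary space of sections. The integers $t$ and
$D$ are those of (\ref{eq: constants}); they depend only on $n$, $r$ and $m$.

\begin{theorem}\label{thm: criterion}
Let $V\subseteq H^0(X,F)$ be finite dimensional. Suppose that
\begin{enumerate}
\item[$(i)$] the map $V\to J^{D+1}_P$ is surjective at some point $P$, and
\item[$(ii)$] every subspace of $V$ of codimension at most $rb(D+1)$ is $m$-stable.
\end{enumerate}
Then every general fat point scheme $Z$ with multiplicities at most $m$ has maximal
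rank on $V$.
\end{theorem}

\begin{proof}
Surjectivity passes to subschemes, and injectivity passes to larger schemes. After
adding reduced points or deleting points, we may therefore assume that
\[
\delta:=\dim V-r\deg Z\quad\text{satisfies}\quad|\delta|<B.
\]
By $(i)$, $\deg Z\ge b(D+1)-B\ge b(D)+D-B\ge b(D)+2B^2$. Selecting points one at a
time, we can write $Z=Z_0+Y$ with
\[
\deg Z_0=b(D)+e,\qquad2B^2\le e\le3B^2.
\]
Fix the space $E$ attached in \S3 to the multiplicities of $Z_0$. It does not
depend on $Y$. We have
\begin{equation}\label{eq: count}
\dim V_D-r\deg Y=re+\delta\ge B^2.
\end{equation}
By $(ii)$ and Corollary \ref{cor: error}, $\dim V_D(-Y)=re+\delta$ for general $Y$.

Regard an element of $\Xi=E\otimes(\kk^r)^*$ as a tuple $\xi=(\xi_1,\ldots,\xi_t)$
of linear forms on $\kk^r$. For $\eta\in\kk^t$ consider the bilinear form
\[
\beta_\eta:V_D(-Y)\times\Xi\longrightarrow\kk,\qquad
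\beta_\eta(f,\xi)=\sum_{i=1}^t\eta_i\,\xi_i(f_D(q_i)).
\]
For $\eta\in(\kk^*)^t$ its left kernel is $V_\eta(-Y)$. Since $\dim\Xi=re$, this
kernel has dimension $\max\{\delta,0\}$ if $\beta_\eta$ has maximal rank, and the
theorem then follows from Proposition \ref{prop: collision}. So suppose that, for
general $Y$, no such $\beta_\eta$ has maximal rank. For $\xi\in\Xi$ put
\[
W_\xi=\{f\in V_D : \xi_i(f_D(q_i))=0\text{ for }i=1,\ldots,t\}.
\]

\noindent
{\it Claim 1.} For general $Y$ there is a nonzero $\xi\in\Xi$ with
$W_\xi(-Y)\ne0$.

Choose $\eta\in(\kk^*)^t$ at which the rank of $\beta_\eta$ attains its maximum on
$\kk^t$. There are nonzero vectors $f$ and $\xi$ in its left and right kernels.
Take a nonzero minor $\gamma$ of $\beta_\eta$ of largest size, and border it by $f$
and $\xi$. For any $\eta'\in\kk^t$, the bordered minor of
$\beta_{\eta+\varepsilon\eta'}$ equals
$\varepsilon\gamma\beta_{\eta'}(f,\xi)+O(\varepsilon^2)$, and it vanishes
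identically in $\varepsilon$. Hence $\beta_{\eta'}(f,\xi)=0$ for all $\eta'$, which
says that $f\in W_\xi$.

\smallskip\noindent
{\it Claim 2.} There is a fixed nonzero $\xi\in\Xi$ such that $W_\xi(-Y')\ne0$ for
general $Y'$, where the multiplicities of $Y'$ are those of $Y$ with fewer than
$re$ of them omitted.

Let $u$ be the number of points of $Y$. The pairs $([\xi],Y)$ with
$W_\xi(-Y)\ne0$ form a closed subset of $\pr^{re-1}\times(X^\circ)^u$. By Claim 1
it has dimension at least $nu$. So its fiber over some $[\xi]$ has an irreducible
component $\Sigma$ of codimension less than $re$ in $(X^\circ)^u$. Let
$(Q_1,\ldots,Q_u)$ be the generic point of $\Sigma$. For fewer than $re$ indices
$j$, the transcendence degree of $\kk(Q_1,\ldots,Q_j)$ over
$\kk(Q_1,\ldots,Q_{j-1})$ is less than $n$. The remaining $Q_j$ are independent
generic points of $X$, so $\Sigma$ dominates the product of the corresponding
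factors. This proves the claim.

\smallskip
For this $\xi$, Lemma \ref{lem: code} shows that more than $t-4B^2$ of the forms
$\xi_i$ are nonzero. By (\ref{eq: onto}) and (\ref{eq: count}),
\[
\dim W_\xi\le r\deg Y+re+B-(t-4B^2).
\]
On the other hand $r\deg Y'\ge r\deg Y-reB$. Since $e\le3B^2$, we obtain
\[
r\deg Y'-\dim W_\xi\ge t-reB-re-B-4B^2\ge t-11rB^3\ge B^2.
\]
The space $W_\xi$ contains $V(-(D+1)P)$, so it is $m$-stable by $(ii)$. Corollary
\ref{cor: error} gives $W_\xi(-Y')=0$, contradicting Claim 2.
\end{proof}

\begin{theorem}\label{thm: main}
Let $X$ be an integral projective variety of dimension $n\ge2$ with an ample line
bundle $\OO(1)$. Let $F$ be a torsion-free sheaf that is slope stable or, more
generally, stable modulo constants. There is a constant $C$ such that, for all
$m\ge1$, all $d\ge Cm^{4n^2}$, and every general fat point scheme $Z$ with
multiplicities at most $m$, the map
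\[
H^0(X,F(d))\longrightarrow H^0(Z,F(d)|_Z)
\]
has maximal rank.
\end{theorem}

\begin{proof}
Choose $c$ with $\OO(c)$ very ample. Each of $F,F(1),\ldots,F(c-1)$ is stable
modulo constants with respect to $\OO(c)$, so we may assume that $\OO(1)$ is very
ample. If $F(d_0)$ is globally generated, then $V=H^0(F(d))$ satisfies hypothesis
$(i)$ of Theorem \ref{thm: criterion} for $d\ge d_0+D$. By Proposition
\ref{prop: sheaves}, it satisfies $(ii)$ if $d\ge Cm^{n+1}$ and
$\kappa d>r(D+1)^n$. Since $D\le12nr^4m^{3n+1}$ and $n(3n+1)\le4n^2$, all of these
inequalities hold for $d\ge Cm^{4n^2}$ with $C$ large.
\end{proof}

We return to the setting of \cite{SVT}. Let $\mathcal H_Z$ be the multigraded
Hilbert function of a fat point scheme $Z\subseteq\pnk$, and let $\reg(Z)$ be the
multigraded regularity of $R/I_Z$ in the sense of Maclagan and Smith. By
Proposition 6.7 of \cite{MS}, a multidegree $\bd\in\N^k$ lies in $\reg(Z)$ exactly
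when $\mathcal H_Z(\bd)=\deg Z$.

\begin{corollary}\label{cor: products}
Let $n=n_1+\cdots+n_k\ge2$. There is a constant $C=C(n)$ such that, if
$Z\subseteq\pnk$ is general with multiplicities at most $m$ and $d_j\ge Cm^{4n^2}$
for all $j$, then
\[
\mathcal H_Z(\bd)=\min\{\dim R_{\bd},\deg Z\}.
\]
In particular, such a $\bd$ lies in $\reg(Z)$ if and only if
$\dim R_{\bd}\ge\deg Z$.
\end{corollary}

\begin{proof}
For large $C$ we have $d_j\ge2b(D+1)\geq D$ for all $j$. Then $V=R_{\bd}$ satisfies
$(i)$ of Theorem \ref{thm: criterion}, and it satisfies $(ii)$ by Lemma
\ref{lem: polynomials}.
\end{proof}

\begin{remark}
Every coordinate of $\bd$ must be bounded below, however many points there are.
Through $2a+1$ points of $\pr^1\times\pr^1$ passes a curve of bidegree $(1,a)$. Its
$m$th multiple vanishes on the scheme $Z$ in which all the points have multiplicity
$m$, although $\dim R_{(m,ma)}\le\deg Z$ for $m\ge2$.
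\end{remark}

\begin{remark}
Theorem \ref{thm: main} has no analogue for stable bundles on curves. Raynaud
\cite{Ra} constructed semistable bundles of slope $g-1$ that have a section after
every twist of degree zero, and some Jordan--H\"older factor of such a bundle has
the same property. For this stable bundle, maximal rank fails in every large degree,
already for reduced points.
\end{remark}

Theorem \ref{thm: main} and Example \ref{ex: unstable} leave one borderline case.

\begin{question}
Does the conclusion of Theorem \ref{thm: main} hold for a Gieseker stable sheaf $F$
that has a subsheaf $F'$ of smaller rank with $p_F-p_{F'}$ constant?
\end{question}

\section{Syzygies of general fat points}

Let $X\subseteq\pr^N$ be a smooth nondegenerate variety of dimension $n\ge2$, and
let $S$ be the coordinate ring of $\pr^N$. The \emph{syzygy bundle}
$M=\Omega_{\pr^N}(1)|_X$ is the kernel of $S_1\otimes\OO_X\to\OO_X(1)$. When $n=2$
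we shall assume that
\begin{equation}\label{eq: surface}
S_1\otimes H^0(\omega_X(1))\longrightarrow H^0(\omega_X(2))
\quad\text{is surjective.}
\end{equation}

For a fat point scheme $Z\subseteq X$, let $\II\subseteq\OO_X$ be its ideal sheaf,
let $I=\bigoplus_dH^0(\II(d))$, and put $\beta_{p,j}=\dim\tor^S_p(I,\kk)_j$. Let $a$
be the least integer with $h^0(\OO_X(a))>\deg Z$, and set
\[
\chi_p=\chi\bigl(\textstyle\bigwedge^pM(a)\bigr)-\binom Np\deg Z.
\]

\begin{theorem}\label{thm: syzygies}
Suppose that $M$ is slope stable, and that (\ref{eq: surface}) holds if $n=2$.
There is a constant $C$ such that, for every general fat point scheme
$Z\subseteq X$ with multiplicities at most $m$ and $\deg Z\ge Cm^{4n^3}$,
\[
\beta_{p,p+a}=\max\{\chi_p,0\},\qquad\beta_{p,p+a+1}=\max\{-\chi_{p+1},0\}
\]
for all $p\ge0$, and all other $\beta_{p,j}$ are zero.
\end{theorem}

For large $a$ we have $I=I_Z/I_X$, and the Betti table of $I_Z$ consists of that of
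$I_X$ followed by these two rows. The equalities
$\beta_{p+1,p+a+1}\,\beta_{p,p+a+1}=0$, for reduced $Z$, are the minimal resolution
conjecture of \cite{Mu}.

We need the stability of all exterior powers of $M$. The passage from the second
tensor power to the higher ones in the next proof is the argument known as Larsen's
alternative \cite{Ka}.

\begin{lemma}\label{lem: exterior}
Under the hypotheses of Theorem \ref{thm: syzygies}, $\bigwedge^pM$ is slope stable
for $0\le p\le N$.
\end{lemma}

\begin{proof}
Stability is insensitive to extensions of algebraically closed fields, so we may
take $\kk=\mathbb C$. We work with the dual $Q=M^*$, which is the quotient of
$L\otimes\OO_X$ by $\OO_X(-1)$, where $L=S_1^*$.

\smallskip\noindent
{\it Claim.} The only endomorphisms of $\Sym^2Q$ and of $\bigwedge^2Q$ are scalars.

The surjections $\Sym^2L\otimes\OO_X\to\Sym^2Q$ and
$\bigwedge^2L\otimes\OO_X\to\bigwedge^2Q$ have kernels $L\otimes\OO_X(-1)$ and
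$Q(-1)$. Kodaira vanishing gives $H^1(\OO_X(-1))=0$, and identifies $H^1(Q(-1))$
with the kernel of $H^2(\OO_X(-2))\to L\otimes H^2(\OO_X(-1))$. This kernel is zero,
by Kodaira vanishing if $n\ge3$ and by (\ref{eq: surface}) and duality if $n=2$. So
both surjections are surjective on global sections.

An endomorphism of $\Sym^2Q$ therefore lifts to an endomorphism $\phi$ of
$\Sym^2L$, which preserves $xL$ for every $[x]\in X$. For distinct points $[x]$ and
$[y]$ of $X$, the intersection $xL\cap yL$ is spanned by $xy$, so $xy$ is an
eigenvector of $\phi$. The eigenvalue is constant because $X\times X$ is
irreducible, and the products $xy$ span $\Sym^2L$ because $X$ is nondegenerate. So
$\phi$ is a scalar. The same argument with $x\wedge y$ applies to $\bigwedge^2Q$,
and the claim follows.

\smallskip
By \cite{UY}, the stable bundle $Q$ carries a Hermite--Einstein metric. Let
$\Gamma$ be the closure of its holonomy group in the unitary group of a fiber
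$Q_0$. A Hermite--Einstein bundle is a direct sum of slope stable bundles, and its
holomorphic endomorphisms are exactly the parallel ones
\cite[Chapters III--V]{Ko}. Hence a symmetric or exterior power of $Q$ is slope
stable if and only if its endomorphisms are scalars, and this happens if and only
if $\Gamma$ acts irreducibly on its fiber.

By the claim, $\dim\End_\Gamma(Q_0\otimes Q_0)=2$. This number also equals
$\dim\End_\Gamma(Q_0\otimes Q_0^*)$, so $\mathfrak{sl}(Q_0)$ is an irreducible
representation of $\Gamma$. The traceless parts of the elements of the Lie algebra
of $\Gamma$ span a subrepresentation of it. If that were zero, the curvature of $Q$
would be scalar, and the real class $2Nc_2(Q)-(N-1)c_1(Q)^2$ would vanish. But
$c_i(Q)=H^i$ for $i=1,2$, where $H$ is the hyperplane class, so this class is
$(N+1)H^2\ne0$. Thus the Lie algebra of $\Gamma$ and the scalars together span
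$\mathfrak{gl}(Q_0)$, and $\Gamma$ acts irreducibly on every $\bigwedge^pQ_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: syzygies}]
Since $h^0(\OO_X(a))>\deg Z$, the integer $a$ is at least a fixed positive multiple
of $(\deg Z)^{1/n}$. So for large $C$, Lemma \ref{lem: exterior} and Theorem
\ref{thm: main} show that $Z$ has maximal rank on $H^0(\OO_X(a-1))$ and on each
$H^0(\bigwedge^pM(a))$. We may also assume that the sheaves $\bigwedge^pM(a)$, and
$\OO_X(d)$ for $d\ge a-n$, have no higher cohomology. It follows that
\begin{equation}\label{eq: natural}
h^0\bigl(\textstyle\bigwedge^pM\otimes\II(a)\bigr)=\max\{\chi_p,0\},\qquad
h^1\bigl(\bigwedge^pM\otimes\II(a)\bigr)=\max\{-\chi_p,0\}.
\end{equation}
By the choice of $a$, we have $I_d=0$ for $d<a$ and $H^1(\II(a))=0$. Moreover
$H^i(\II(a+1-i))=H^i(\OO_X(a+1-i))=0$ for $i\ge2$. So $I$ is $(a+1)$-regular, and
$\beta_{p,p+q}=0$ unless $q=a$ or $q=a+1$.

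Computing Tor with the Koszul complex, we find that $\tor^S_p(I,\kk)_{p+q}$ is the
cokernel of the map
$\bigwedge^{p+1}S_1\otimes I_{q-1}\to H^0(\bigwedge^pM\otimes\II(q))$ coming from
the exact sequence
\[
0\to\textstyle\bigwedge^{p+1}M\otimes\II(q-1)\to
\bigwedge^{p+1}S_1\otimes\II(q-1)\to\bigwedge^pM\otimes\II(q)\to0.
\]
For $q=a$ this cokernel is $H^0(\bigwedge^pM\otimes\II(a))$, since $I_{a-1}=0$. For
$q=a+1$ it is $H^1(\bigwedge^{p+1}M\otimes\II(a))$, since $H^1(\II(a))=0$. Now
apply (\ref{eq: natural}).
\end{proof}

\begin{corollary}\label{cor: examples}
The conclusion of Theorem \ref{thm: syzygies} holds in each of the following cases.
\begin{enumerate}
\item[$(i)$] $X=\pr^n$ with $n\ge2$. The resolution of $I_Z$ is then given by
(\ref{eq: resolution}).
\item[$(ii)$] $n\ge3$ and $\Pic X$ is generated by $\OO_X(1)$. This includes smooth
complete intersections and Grassmannians of dimension at least three.
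\item[$(iii)$] $X$ is any smooth projective variety of dimension $n\ge2$, embedded
by the complete linear system of a sufficiently high power of an ample line bundle.
\end{enumerate}
\end{corollary}

\begin{proof}
In cases $(i)$ and $(ii)$, a subsheaf of $M$ of rank $q$, with $0<q<N$, has
determinant $\OO_X(c)$ for some $c$, and this line bundle embeds in
$\bigwedge^qM$. Since $\bigwedge^qM\subseteq\bigwedge^{q-1}S_1\otimes M$ and
$H^0(M)=0$, we have $c\le-1$. Thus $c/q<-1/N$, and $M$ is slope stable. For $\pr^2$
the target of (\ref{eq: surface}) is zero. The value of $\chi_p$ in
(\ref{eq: resolution}) comes from Bott's formula for $h^0(\Omega^p_{\pr^n}(p+a))$.

In case $(iii)$, the slope stability of $M$ is a theorem of Ein, Lazarsfeld and
Mustopa \cite{ELM} for surfaces and of Rekuski \cite{Re} in all dimensions.
Condition (\ref{eq: surface}) follows from Serre vanishing on $X\times X$, applied
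to the ideal of the diagonal twisted by $\OO_X\boxtimes\omega_X$.
\end{proof}

\begin{remark}
Some stability hypothesis on $M$ is necessary. Let $P_X$ be the Hilbert polynomial
of $X$. Then $p_M(a)=P_X(a)-(P_X(a+1)-P_X(a))/N$, so
$P_X(a-1)\le\lceil p_M(a)\rceil<P_X(a)$ for $a\gg0$. Let $Z$ consist of
$\lceil p_M(a)\rceil$ general reduced points. If $M$ is slope unstable, Example
\ref{ex: unstable} shows that $M\otimes\II(a)$ has both $h^0\ne0$ and $h^1\ne0$.
Hence $\beta_{1,a+1}\beta_{0,a+1}\ne0$, and the minimal resolution conjecture fails
on $X$ for arbitrarily large numbers of points. For smooth varieties of dimension
at least three, the asymptotic form of the conjecture is thus decided in every case
except when $M$ is slope semistable but not stable.
\end{remark}

\appendix
\section{Sections of subsheaves}

Here we prove the estimate (\ref{eq: subsheaf}), by a variant of an argument from
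the construction of moduli spaces of sheaves \cite[\S4.4]{HL}. Let $\OO(1)$ be very
ample on the integral projective variety $X$, and let $v=(\deg X)/n!$. For a nonzero
torsion-free sheaf $G$, define $\hat\mu(G)$ by
$p_G(d)=v(d^n+n\hat\mu(G)d^{n-1}+\cdots)$. We use two results.

The Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL} provides a constant
$c\ge0$ such that every $\hat\mu$-semistable torsion-free sheaf $G$ of rank at most
$r$ satisfies
\[
h^0(G(d))\le v\,(\rk G)\max\{d+\hat\mu(G)+c,0\}^n\quad\text{for all $d$.}
\]
Grothendieck's lemma \cite[Lemma 1.7.9]{HL} says that the torsion-free quotients of
$F$ with $\hat\mu$ bounded above form a bounded family.

\begin{lemma}\label{appendix lemma}
If $F$ is stable modulo constants, there are constants $\kappa>0$ and $d_0$ such
that
\[
h^0(F'(d))\le(\rk F')\,p_F(d)-\kappa d
\]
for all $d\ge d_0$ and all $F'\subseteq F$ with $0<\rk F'<r$.
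\end{lemma}

\begin{proof}
We may assume that $F'$ is saturated. Put $r'=\rk F'$ and $\hat\mu=\hat\mu(F)$.

Suppose first that $\hat\mu(F')\le\hat\mu-rc-1$. All Harder--Narasimhan factors of
$F'$ have slope at most $\hat\mu$, by the hypothesis on $F$, and the last has slope
at most $\hat\mu(F')$. So for $d$ beyond a bound independent of $F'$,
\[
h^0(F'(d))\le v\bigl((r'-1)(d+\hat\mu+c)^n+(d+\hat\mu+c-rc-1)^n\bigr).
\]
The right side has the same leading term as $r'p_F(d)$ and a smaller coefficient of
$d^{n-1}$. Since $n\ge2$, the required inequality follows.

The remaining subsheaves form a bounded family, by Grothendieck's lemma applied to
$F/F'$. They have finitely many Hilbert polynomials, and $h^0(F'(d))=r'p_{F'}(d)$
for $d$ beyond a uniform bound. Each of the finitely many polynomials
$r'(p_F-p_{F'})$ tends to $+\infty$, so all of them eventually exceed $\kappa d$ for
some $\kappa>0$.
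\end{proof}

\end{document}
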